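\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{{\mathbb E}}
\newcommand{\N}{{\mathbb N}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Y}{{\mathbb Y}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\bi}{\mathbf{i}}

\swapnumbers
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\begin{document}

\title{Sharpness of the phase transition in continuum percolation on $\R^d$
under the minimal moment condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
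\maketitle

\begin{abstract}
\noindent We study the Poisson Boolean model on $\R^d$, $d\ge2$, with grains of
unbounded size. For balls with an arbitrary radius distribution of finite $d$-th
moment, we prove that the probability of crossing a large annulus tends to zero
at every subcritical intensity. For $d\ge3$ this was known under a moment of
order $5d-3$, and for power laws outside a countable set of exponents. The proof
uses no symmetry. It allows arbitrary compact grains up to a fixed size, provided
that each larger grain is star-shaped with respect to a ball of comparable
radius. As a consequence we determine which moments of the radius of a typical
cluster are finite throughout the subcritical regime, and when its mean number of
grains is finite.
\end{abstract}

\section{Introduction}

Let $d\ge2$ and let $\Q$ be a probability measure on the space $\cC^d$ of compact
subsets of $\R^d$ that contain the origin. Put $\nu:=\lambda^d\otimes\Q$, where
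$\lambda^d$ is Lebesgue measure, and let $\xi_t$ be a Poisson process on
$\R^d\times\cC^d$ with intensity measure $t\nu$. A point $b=(x_b,K_b)$ is called
a \emph{grain} and is identified with the set $x_b+K_b$. It has \emph{center}
$x_b$ and \emph{radius} $\rho(b):=\rho(K_b)$, where $\rho(K):=\max_{z\in K}|z|$.
The closed Euclidean ball of radius $r$ around $x$ is $B_r(x)$, and
$B_r:=B_r(0)$. We make two assumptions.
\begin{itemize}
\item[(A1)] $\int\rho^d\,d\Q<\infty$.
\item[(A2)] There are $R\ge1$ and $\kappa\in(0,1]$ such that $\Q$-almost every
$K$ with $\rho(K)>R$ is star-shaped with respect to each point of
$B_{\kappa\rho(K)}$.
\end{itemize}
Assumption (A2) holds for balls with any radius distribution. It holds for convex
bodies with a bounded ratio of diameter to inradius, centered at an incenter and
oriented in any way. It is void for uniformly bounded grains. Given (A2),
assumption (A1) only excludes the case in which the grains cover $\R^d$ for every
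$t>0$; see \cite{Hal85}.

A \emph{path} is a finite sequence of distinct grains in which consecutive grains
intersect, and \emph{clusters} are the corresponding connected components. Let
$Z_0\sim\Q$ be independent of $\xi_t$. The \emph{zero cluster} $C_0(t)$ is the
cluster of $(0,Z_0)$ in $\xi_t\cup\{(0,Z_0)\}$. We write $|C_0(t)|$ for its number
of grains and $\rho(C_0(t))$ for the supremum of $|z|$ over their union.

Ziesche \cite{Zie18} proved that the phase transition is sharp when the grains
are uniformly bounded. Our purpose is to replace boundedness by (A1) and (A2).
Section~\ref{sec:prelim} collects tools for Poisson processes and annulus
crossings. Section~\ref{sec:main} states the theorem, compares it with earlier
work and explains the proof. The equality of the critical intensities is proved
in Sections~\ref{sec:connect} and~\ref{sec:infinite}. The consequences for the
zero cluster are derived in Section~\ref{sec:size}.

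\section{Preliminaries}\label{sec:prelim}

We couple the processes $\xi_t$ by giving each grain a birth time, so that
$\xi_t$ consists of the grains born up to time $t$. The grains of radius at most
$r$ form $\xi_t^{\le r}$, and $\xi_t^{<r}$ is defined likewise. For a
configuration $\eta$, we write $\eta|\Lambda$ for its grains with center in
$\Lambda\subset\R^d$. For $A,A'\subset\R^d$, the event ``$A\lr A'$ in $\eta$''
means that $A\cap A'\ne\emptyset$ or that some path of $\eta$ begins with a grain
meeting $A$ and ends with a grain meeting $A'$. Positive constants $c,C$ may
change from line to line.

We use the following standard facts about a Poisson process $\eta$ with diffuse
intensity measure $t\mu$. The Mecke equation
\[
\E\sum_{b\in\eta}F(b,\eta)=t\int\E F(b,\eta\cup\{b\})\,\mu(db),
\]
its multivariate form, and, for finite $\mu$, the Margulis--Russo formula
\[
\frac{d}{dt}\P[\eta\in A]=\int\E[\ind_A(\eta\cup\{b\})-\ind_A(\eta)]\,\mu(db)
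\]
are in \cite[Chapters 4 and 19]{LP17}. Increasing events are positively
correlated (Harris--FKG inequality, \cite[Chapter 20]{LP17}). The probability
that two connection events are realized by disjoint sets of points is at most the
product of their probabilities (BK inequality, \cite{Ber96,HHLM19}).

We also use the \emph{Markov property} of clusters. Let $\mu$ be finite, add
finitely many deterministic vertices to $\eta$, and form a graph by a measurable
symmetric adjacency relation. Let $\cS$ be the union of the components that have
a vertex in a given measurable set $\cA$. Given $\cS$, the process
$\eta\setminus\cS$ is Poisson, with intensity measure $t\mu$ restricted to the
points that are neither in $\cA$ nor adjacent to $\cS$. This follows by applying
the multivariate Mecke equation to the points of $\cS$.

The critical intensity is
\[
t_c:=\sup\{t\ge0\mid\P[|C_0(t)|=\infty]=0\}.
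\]
By the Mecke equation it is also the threshold for the existence of an infinite
cluster in $\xi_t$. Let $t_c(r)$ be the corresponding threshold for
$\xi_t^{\le r}$, and put $t_c^*:=\lim_{r\to\infty}t_c(r)\ge t_c$. Define
\[
E(s):=\{B_s\lr B_{2s}^c\},\qquad f_t(s):=\P[E(s)\text{ in }\xi_t].
\]
By \cite[Theorem 3.1]{Zie18}, the radius of the zero cluster has an exponential
tail if the grains are uniformly bounded and the intensity is below the critical
one. The Mecke equation and a union bound therefore give
\begin{equation}\label{eq:bounded}
\lim_{s\to\infty}\P[E(s)\text{ in }\xi_t^{\le r}]=0\qquad\text{for }t<t_c(r).
\end{equation}
Put $\beta(r):=\int\rho^d\ind\{\rho>r\}\,d\Q$. By (A1), $\beta(r)\to0$ as
$r\to\infty$, and
\begin{equation}\label{eq:large}
\nu\{b\mid\rho(b)>r,\ b\cap B_s\ne\emptyset\}\le C(1+s/r)^d\beta(r).
\end{equation}
In particular, almost surely only finitely many grains meet any bounded set.

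The next two lemmas are versions of the renormalization of Gou\'er\'e
\cite{Gou08}. Fix $L:=1000$.

\begin{Lem}\label{lem:square}
There is $c_*=c_*(d)\ge1$ with the following property. If $r\le s$ and $\eta$ is
$\xi_t^{\le r}$ or $\xi_t^{<r}$, then
\[
\P[\text{a path of $\eta$ with diameter at least $Ls/10$ meets }B_{2Ls}]
\le c_*\,\P[E(s)\text{ in }\eta]^2 .
\]
\end{Lem}

\begin{proof}
Such a path covers a point $x\in B_{2Ls}$ and a point $x'$ with
$20s\le|x-x'|\le22s$. Choose $w,w'\in(s/d)\Z^d$ within distance $s$ of $x,x'$.
The translates of $E(s)$ by $w$ and $w'$ both occur. They are independent, since
they depend on the grains centered in $B_{3s}(w)$ and $B_{3s}(w')$. The number of
possible pairs $(w,w')$ depends only on $d$.
\end{proof}

Put $\eps_0:=1/(8c_*)$. Lemma~\ref{lem:square} and \eqref{eq:large} yield
\begin{equation}\label{eq:renorm}
f_t(Ls)\le c_*f_t(s)^2+Ct\beta(s).
\end{equation}

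\begin{Lem}\label{lem:dichotomy}
For each $t$, either $f_t(s)\to0$ as $s\to\infty$, or $f_t(s)\ge2\eps_0$ for all
large $s$. The first alternative holds on an open subset of $[0,\infty)$.
\end{Lem}

\begin{proof}
Suppose that $f_t(s)<2\eps_0$ and $Ct\beta(s)<\eps_0$ for one $s$, with $C$ from
\eqref{eq:renorm}. By induction $f_t(L^ks)<2\eps_0$ and
$f_t(L^{k+1}s)\le f_t(L^ks)/4+Ct\beta(L^ks)$, so $f_t(L^ks)\to0$. Covering
$B_{s''}$ by balls of radius $s'$ shows that $f_t(s'')\le Cf_t(s')$ for
$4s'\le s''\le4Ls'$. Hence $f_t\to0$. Both assumed inequalities are open
conditions in $t$.
\end{proof}

\section{A sharp phase transition for unbounded grains}\label{sec:main}

If the radii have a heavy tail, a single large grain already prevents exponential
decay. Sharpness is then expressed, as in \cite{GT19,DRT20,DT22}, through a
second critical intensity
\[
\hat t_c:=\sup\{t\ge0\mid f_t(s)\to0\text{ as }s\to\infty\}.
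\]
Clearly $\hat t_c\le t_c$, and $\hat t_c>0$ by Lemma~\ref{lem:dichotomy}.

\begin{Thm}\label{thm:main}
Assume (A1) and (A2). Then
\[
\hat t_c=t_c=\lim_{r\to\infty}t_c(r).
\]
In addition:
\begin{enumerate}
\item If $0<t<t_c$, then $f_t(s)\to0$ as $s\to\infty$, and for every $p>0$
\begin{align}
\E\,\rho(C_0(t))^p<\infty&\iff\int\rho^{d+p}\,d\Q<\infty,\label{eq:radius}\\
\E\,|C_0(t)|<\infty&\iff\int\rho^{2d}\,d\Q<\infty.\label{eq:number}
\end{align}
\item If $t=t_c<\infty$, then $\liminf_{s\to\infty}f_t(s)>0$ and
$\E\,|C_0(t)|=\infty$.
\end{enumerate}
\end{Thm}

For balls, the identity $\hat t_c=t_c$ was proved under (A1) in the plane by
Ahlberg, Tassion and Teixeira \cite{ATT18}. Duminil-Copin, Raoufi and Tassion
\cite{DRT20} proved it in every dimension under a moment of order $5d-3$. The
closest work is that of Dembin and Tassion \cite{DT22}. They obtained it for
radius densities proportional to $r^{-d-1-\delta}\ind\{r\ge1\}$, for all
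$\delta>0$ outside a countable set. They also proved $t_c=t_c^*$ for balls under
(A1). The recent results for random connection models in \cite{CL25} exclude
balls of unbounded radius, and those in \cite{CK25} require all exponential
moments of the volume. Theorem~\ref{thm:main} settles the question for every
radius distribution in every dimension. For balls and $t<\hat t_c$, the
equivalences in item 1 are due to Gou\'er\'e and Th\'eret \cite{GT19}.

Two things are not proved here. We do not know whether (A2) can be omitted. We
also do not extend the linear lower bound on the percolation probability, known
from \cite{Zie18} for bounded grains and from \cite{DRT20} for balls with a
moment of order $5d-3$.

For uniformly bounded grains the theorem follows from \cite[Theorem 3.1]{Zie18}
and Lemma~\ref{lem:dichotomy}. From now on we assume that $\rho$ is unbounded
under $\Q$. By (A2), $Z_0$ then contains any given ball $B_r$ with positive
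probability.

In the rest of this section and in the next two we suppose that
$\hat t_c<t_c^*$, and we derive a contradiction. Put $s_n:=L^n$. For
$\hat t_c<t<t_c^*$ define the radius that is needed to cross at scale $s_n$,
\[
r_n=r_n(t):=\sup\{r\ge0\mid\P[E(s_n)\text{ in }\xi_t^{<r}]\le\eps_0\}.
\]
It is nonincreasing in $t$. For any $\alpha>0$, Lemma~\ref{lem:dichotomy} and
\eqref{eq:large} give $\P[E(s_n)\text{ in }\xi_t^{\le\alpha s_n}]>\eps_0$ for
large $n$. Together with \eqref{eq:bounded} this shows
\begin{equation}\label{eq:rn}
r_n\to\infty,\qquad r_n/s_n\to0 .
\end{equation}
Only finitely many grains meet $B_{2s_n}$. Monotone limits in $r$ and iteration
of Lemma~\ref{lem:square} therefore give, for large $n$ and all $J\ge0$,
\begin{equation}\label{eq:critical}
\P[E(s_n)\text{ in }\xi_t^{\le r_n}]\ge\eps_0,\qquad
\P[E(s_{n+J})\text{ in }\xi_t^{<r_n}]\le8^{-J}\eps_0 .
\end{equation}
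In particular $r_n\le r_{n+1}$ for large $n$.

Here is the idea of the proof. We first show that, at a slightly higher
intensity, two balls of radius $\kappa r_n$ at a distance of order $s_n$ are
connected with probability bounded away from zero. By \eqref{eq:critical}, a
crossing at scale $s_{n+1}$ is likely to pass through grains of radius at least
$r_n$. So a lower bound $q$ at scale $s_n$ gives a bound of order $q^2$ at the
next scale. Counting pivotal grains improves this to a negative power of
$\log(1/q)$. The improvement is strong enough to run through all scales with a
summable increase of the intensity.

Since $r_n/s_n\to0$, these connections cross many independent annuli. This is
possible only if grains of radius at least $r_n$ are numerous at some scales
$s_n$. At a suitable scale we then find long paths starting everywhere, and a
further small increase of the intensity joins them to an infinite cluster of
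bounded grains. The use of large grains as starting points of new connections
comes from \cite{DT22}.

\section{Lower bounds for connection probabilities}\label{sec:connect}

\begin{Prop}\label{prop:connect}
Let $\hat t_c<t<t_c^*$, $t'>t$ and $r_n=r_n(t)$. There is $c\in(0,1)$ such that
for every large $n$ there is $v_n\in\R^d$ with $cs_n\le|v_n|\le12s_n$ and
\[
\P\big[B_{\kappa r_n}\lr B_{\kappa r_n}(y)\text{ in }
\xi_{t'}^{\le r_n}|B_{10s_n}\big]\ge c\qquad\text{for all }y\in B_{cs_n}(v_n).
\]
\end{Prop}

To accommodate small grains of arbitrary shape, we temporarily relax the notion
of contact. Put $R':=4R/\kappa$. For $h\in[0,1]$, two grains are
\emph{$h$-adjacent} if they intersect, or if both have radius at most $R'$ and
their distance is at most $h$. We write $A\lr_hA'$ when consecutive grains of the
connecting path need only be $h$-adjacent. Its first and last grains must still
meet $A$ and $A'$. A reader interested only in balls can use ordinary adjacency
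throughout and skip Lemma~\ref{lem:tolerance}.

In the next two lemmas we fix $h$ and a measurable set $\Y$ of grains with
$\nu(\Y)<\infty$. We put $\eta_t:=\xi_t\cap\Y$ and use $h$-adjacency. For
$a,b\in\Y$, let $\tau_t(a,b)$ be the probability that $a$ and $b$ are in the same
component of $\eta_t\cup\{a,b\}$. The first lemma combines Menshikov's
decomposition at pivotal points \cite{Men86} with a use of the BK inequality in
the manner of Aizenman and Barsky \cite{AB87}. What matters is that its constants
do not depend on $\Y$, $\Q$ or $t$.

\begin{Lem}\label{lem:pivotal}
Let $m\in\N$ and $D,\delta>0$. Suppose that $\tau_t(a,b)\le1/(4m^2)$ for all
$a,b\in\Y$ with $|x_a-x_b|\ge D$. Then
$\tau_{te^{-\delta}}(o,o')\le e^{-\delta m/2}$ for all $o,o'\in\Y$ with
$|x_o-x_{o'}|\ge mD$.
\end{Lem}

\begin{proof}
Let $F$ be the event that $o$ and $o'$ are connected. We may assume $\P[F]>0$.
On $F$, let $b_1,\dots,b_N$ be the points of $\eta_t$ that lie on every path from
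$o$ to $o'$, in the order in which these paths visit them. Put $b_0:=o$ and
$b_{N+1}:=o'$. We claim that for each $i\ge0$
\begin{equation}\label{eq:link}
\P[F,\ N\ge i,\ |x_{b_i}-x_{b_{i+1}}|\ge D]\le\frac1{4m^2}\,\E[(N+1)\ind_F].
\end{equation}

Consider first the contribution of $1\le i<N$. Fix $a,b\in\Y$ with
$|x_a-x_b|\ge D$. They are not adjacent, as $\tau_t(a,b)<1$. Let $\cS,\cS'$ be
the components of $o,o'$ in $\eta_t\cup\{o,o'\}$, and let
$\eta':=\eta_t\setminus(\cS\cup\cS')$. Let $G$ be the event that $a$ is adjacent
to $\cS$ but not to $\cS'$, that $b$ is adjacent to $\cS'$ but not to $\cS$, and
that exactly $i-1$ points of $\eta_t$ are pivotal for the connection of $o$ to
$a$ in $\cS\cup\{a\}$. This event is determined by $(\cS,\cS')$.

In the configuration $\eta_t\cup\{a,b\}$ we have $a=b_i$ and $b=b_j$ for some
$j>i$ if and only if $G$ occurs and $a,b$ are connected through $\eta'$. If
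$j=i+1$, no single point of $\eta'$ separates them. By Menger's theorem there are
then two disjoint such connections. Given $(\cS,\cS')$, the process $\eta'$ is
Poisson with a restriction of the original intensity measure. So the conditional
probability $\pi$ of one connection is at most $1/(4m^2)$. By the BK inequality,
that of two disjoint connections is at most $\pi^2\le\pi/(4m^2)$. Thus, in
$\eta_t\cup\{a,b\}$,
\[
\P[a=b_i,\ b=b_{i+1}]\le\frac1{4m^2}\,\P[a=b_i,\ b=b_j\text{ for some }j>i].
\]
Integrating over $(a,b)$ and applying the Mecke equation on both sides bounds
this contribution by $\E[(N-i)^+\ind_F]/(4m^2)$.

For $i=0$, take $a=o$, do not reveal $\cS$, and omit the conditions involving
$\cS$. For the contribution of $N=i$, take $b=o'$, do not reveal $\cS'$, and omit
the conditions involving $\cS'$. The same argument bounds the latter contribution
by $\P[F]/(4m^2)$. This proves \eqref{eq:link}.

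If $N<m$, then $|x_{b_i}-x_{b_{i+1}}|\ge D$ for some $i<m$. Hence
\[
\P[N<m\mid F]\le\frac{\E[N\mid F]+1}{4m}.
\]
If $\E[N\mid F]<m/2$, the left side exceeds $1/2$ by Markov's inequality, while
the right side is at most $3/8$. So $\E[N\mid F]\ge m/2$. The hypothesis also
holds at all smaller intensities. By the Margulis--Russo and Mecke formulas,
$\frac{d}{du}\log\tau_{te^u}(o,o')\ge m/2$ for $u\le0$. Integrate over
$[-\delta,0]$.
\end{proof}

The second lemma is a sprinkling argument of the kind used in \cite{GM90}.

\begin{Lem}\label{lem:glue}
Let $\cA\subset\Y$ be measurable, and let $\cS$ be the union of the components of
$\eta_t$ that contain a grain of $\cA$. Let $A\subset\R^d$ be compact and put
$g(b):=\P[b\lr_hA\text{ in }\eta_t]$ for deterministic $b$. Given $\cS$, the
probability that some path of $\eta_{te^\delta}$ begins in $\cA$ and ends with a
grain meeting $A$ is at least $(1-e^{-\delta})\max_{b\in\cS}g(b)$.
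\end{Lem}

\begin{proof}
Call a grain exposed if it is in $\cA$ or adjacent to $\cS$. By the Markov
property, we obtain the conditional law of $\eta_{te^\delta}\setminus\cS$ from an
independent copy of $\eta_{te^\delta}$ by keeping each exposed grain with
probability $1-e^{-\delta}$ and keeping all other grains. Fix $b\in\cS$. If $b$
meets $A$ there is nothing to prove. Otherwise the copy contains a path from $b$
to $A$ with probability at least $g(b)$. Its first grain is exposed, and it
suffices that its last exposed grain is kept.
\end{proof}

Next we show, by an interpolation as in \cite{AG91}, that a small $h$ is worth
less than a small increase of the intensity.

\begin{Lem}\label{lem:tolerance}
For $t,\delta>0$ there are $h\in(0,1]$ and $R''$ such that, for all $r\ge R''$,
$s\ge1$ and compact $A,A'$,
\[
\P[A\lr_hA'\text{ in }\xi_t^{\le r}|B_s]\le
\P[A\lr A'\text{ in }\xi_{t+\delta}^{\le r}|B_s].
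\]
\end{Lem}

\begin{proof}
Choose $R''$ with $\Q(6R'/\kappa\le\rho\le R'')>0$. Call two grains a near pair
if they are $h$-adjacent but disjoint. By dominated convergence,
\[
\gamma(h):=\iint\lambda^d\{x\mid(0,K),(x,K')\text{ is a near pair}\}\,
\Q(dK)\,\Q(dK')\to0\quad\text{as }h\to0.
\]
In $\xi_u^{\le r}|B_s$ join all intersecting grains, and join each near pair
independently with probability $w$. Let $P(u,w)$ be the probability that $A$ and
$A'$ are connected. Conditioning on the number of grains shows that $P$ is
continuously differentiable. We have $\partial_uP=\int\pi(a)\,\nu(da)$, where $a$
ranges over the grains with $x_a\in B_s$ and $\rho(a)\le r$, and $\pi(a)$ is the
probability that adding $a$ creates the connection. By the Mecke equation,
$\partial_wP$ is $u^2/2$ times the integral over near pairs $(b,b')$ of the
probability $\pi(b,b')$ that their edge is pivotal once $b,b'$ are added.

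Suppose that $|x_a-x_b|\le1$ and $6R'/\kappa\le\rho(a)\le R''$. By (A2), $a$
contains $B_{3R'+2}(x_b)$. So it contains $b,b'$ and meets all their neighbors,
which gives $\pi(b,b')\le\pi(a)$. The set of such $a$ with $x_a\in B_s$ has
$\nu$-measure at least some $c>0$ independent of $b,r,s$. Averaging over it gives
$\partial_wP\le Cu^2\gamma(h)\,\partial_uP$. If
$C(t+\delta)^2\gamma(h)\le\delta$, then $w\mapsto P(t+\delta(1-w),w)$ is
nonincreasing. Compare $w=1$ with $w=0$.
\end{proof}

Now fix $t$ as in Proposition~\ref{prop:connect}. Choose $n_0$ such that, for
$n\ge n_0$, \eqref{eq:critical} holds, $\kappa r_n>R'$ and $r_n\le s_n/10$. For
$n\ge n_0$ and $u\in[0,1]$ put
\begin{align*}
\psi_{n,u}(y)&:=\P\big[B_{\kappa r_n}\lr_uB_{\kappa r_n}(y)\text{ in }
\xi_{te^u}^{\le r_n}|B_{10s_n}\big],\\
q_n(u)&:=\frac1{\lambda^d(B_{12s_n})}\int\psi_{n,u}(y)\,dy .
\end{align*}
Both are nondecreasing in $u$. The function $\psi_{n,u}$ equals $1$ on
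$B_{2\kappa r_n}$ and vanishes outside $B_{12s_n}$, so
\begin{equation}\label{eq:trivial}
c\,(r_n/s_n)^d\le q_n(u)\le1 .
\end{equation}
Star-shapedness allows us to spread a bound at one point over a whole ball.

\begin{Lem}\label{lem:contract}
Let $\delta>0$, $u+\delta\le1$, $\eps:=\delta/(4dR')$ and $v\ne0$. Then
$\psi_{n,u+\delta}(y)\ge\psi_{n,u}(v)$ whenever
$|y-(1-\eps)v|\le\kappa\eps|v|/2$.
\end{Lem}

\begin{proof}
There is a linear map $T$ with $Tv=y$ and $\|T-(1-\eps)I\|\le\kappa\eps/2$. It
satisfies $\|T\|\le1$, $\|T-I\|\le2\eps$ and
$|\det T|\ge(1-3\eps/2)^d\ge e^{-\delta}$. Move the centers without changing the
shapes, that is, replace $b$ by $b^T:=(Tx_b,K_b)$. The image of
$\xi_{te^u}^{\le r_n}|B_{10s_n}$ is a Poisson process dominated by
$\xi_{te^{u+\delta}}^{\le r_n}|B_{10s_n}$.

Let $z\in b$. The distance from $Tz$ to $b^T$ is at most $2\eps\rho(b)$. If
$\rho(b)>R$, then $(1-\eps)K_b+\eps B_{\kappa\rho(b)}\subset K_b$ by (A2), and so
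\[
B_{\kappa\eps\rho(b)/2}(Tz)\subset b^T .
\]
For $\rho(b)>R'$ this ball has radius greater than $2\eps R$. Hence two
intersecting grains still intersect after the move if one of them has radius
greater than $R'$. This applies also to the balls $B_{\kappa r_n}$ and
$B_{\kappa r_n}(v)$, regarded as grains. Two $u$-adjacent grains of radius at
most $R'$ end up at distance at most $u+4\eps R'\le u+\delta$. Thus every
connecting path is mapped to a connecting path.
\end{proof}

\begin{Lem}\label{lem:recursion}
There is $C$ such that, for all $n\ge n_0$, $u\ge0$ and $\delta>0$ with
$u+4\delta\le1$,
\[
\frac1{q_{n+1}(u+4\delta)}\le
C\,\delta^{-2d-2}\Big(\log\frac2{\delta\,q_n(u)}\Big)^{d+2}.
\]
\end{Lem}

\begin{proof}
Write $s:=s_{n+1}$, $r:=r_{n+1}$ and $q:=q_n(u)$. We use Lemmas~\ref{lem:pivotal}
and~\ref{lem:glue} with $h=u$ and $\Y:=\{b\mid x_b\in B_{4s},\ \rho(b)\le r\}$.
Let
\begin{align*}
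\cA_1&:=\{b\in\Y\mid\rho(b)\ge r_n,\ |x_b|\le1.2s\},\\
\cA_2&:=\{b\in\Y\mid\rho(b)\ge r_n,\ 1.8s\le|x_b|\le3s\}.
\end{align*}
By \eqref{eq:critical} and Lemma~\ref{lem:square}, the following has probability
at least $7\eps_0/8$: the event $E(s)$ occurs in $\xi_t^{\le r}$, and no path of
$\xi_t^{<r_n}$ with diameter at least $s/10$ meets $B_{2s}$. In that case stop a
crossing path at its first grain not contained in $B_{2s}$. The first and the
last of its grains with radius at least $r_n$ belong to $\cA_1$ and $\cA_2$
respectively. So with probability at least $7\eps_0/8$ a path of $\eta_{te^u}$
joins $\cA_1$ to $\cA_2$.

Almost every $b\in\cA_1\cup\cA_2$ contains $B_{\kappa r_n}(x_b)$, and
$B_{10s_n}(x_b)\subset B_{4s}$. Therefore
\begin{equation}\label{eq:seed}
\int_{B_{12s_n}(x_b)}\P[b\lr_uB_{\kappa r_n}(y)\text{ in }\eta_{te^u}]\,dy
\ge cqs^d .
\end{equation}
Apply Lemma~\ref{lem:glue} with $\cA=\cA_1$ and $A=B_{\kappa r_n}(y')$, and
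integrate over $1.7s\le|y'|\le4s$. By \eqref{eq:seed} there is a deterministic
$y'$ in this range such that, with probability at least $c\delta q$, a path of
$\eta_{te^{u+\delta}}$ joins $\cA_1$ to $o':=B_{\kappa r_n}(y')$. Apply the lemma
again, now with $\cA$ the set of grains meeting $o'$, and use \eqref{eq:seed} for
$b\in\cA_1$. We find $o:=B_{\kappa r_n}(y)$ with $|y|\le1.3s$ and
\[
\tau_{te^{u+2\delta}}(o,o')\ge p:=c\delta^2q^2 .
\]
Here $o,o'$ are regarded as elements of $\Y$. Their centers are at least $s/3$
apart.

Put $m:=\lceil2\delta^{-1}\log(2/p)\rceil$ and $D:=s/(3m)$. We claim that
\begin{equation}\label{eq:step}
q_{n+1}(u+4\delta)\ge c\,\delta^dm^{-d-2}.
\end{equation}
If $D\le10r$, this follows from \eqref{eq:trivial}. So let $D>10r$. Since
$p>e^{-\delta m/2}$, Lemma~\ref{lem:pivotal} provides $a,b\in\Y$ with
$|x_a-x_b|\ge D$ and $\tau_{te^{u+3\delta}}(a,b)>1/(4m^2)$. They are not
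adjacent, and their neighbors meet $B_{2r}(x_a)$ and $B_{2r}(x_b)$ respectively.
Cover each of these two balls by a bounded number of balls of radius $\kappa r$
centered in it. Some pair of covering balls, with centers $x$ and $x'$, is
connected with probability at least $c/m^2$. Since $B_{4s}\subset B_{10s}(x)$,
the vector $v:=x'-x$ satisfies
\[
|v|\ge D/2,\qquad\psi_{n+1,u+3\delta}(v)\ge c/m^2 .
\]
By Lemma~\ref{lem:contract}, $\psi_{n+1,u+4\delta}\ge c/m^2$ on a ball of radius
$c\delta s/m$. This proves \eqref{eq:step}. The lemma follows because
$m\le C\delta^{-1}\log(2/(\delta q))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:connect}]
Let $h$ be given by Lemma~\ref{lem:tolerance} for the intensities $(t+t')/2$ and
$t'$. Choose $u_0>0$ with $2u_0\le h$ and $te^{2u_0}\le(t+t')/2$, and put
$u_j:=2^{-j}u_0$. We show by induction on $n\ge n_0$ that, for a large constant
$H$,
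\begin{equation}\label{eq:induction}
q_n(u_j)\ge e^{-H(j+1)}\qquad\text{for all }j\ge0 .
\end{equation}
For $n=n_0$ it suffices that $e^{-H}\le q_{n_0}(0)$. Suppose that
\eqref{eq:induction} holds for $n$. Lemma~\ref{lem:recursion} with $u=u_{j+1}$
and $\delta=u_{j+1}/4$ gives, for $H\ge1$,
\[
\frac1{q_{n+1}(u_j)}\le C'\,4^{(d+1)j}\big(H(j+2)\big)^{d+2},
\]
where $C'$ depends on $u_0$ but not on $n$, $j$ or $H$. If $H$ is large, the
right side is at most $e^{H(j+1)}$ for every $j\ge0$. This proves
\eqref{eq:induction}.

In particular $q_n(u_0)\ge e^{-H}$. As $\psi_{n,u_0}\le1$, there is $v$ with
$cs_n\le|v|\le12s_n$ and $\psi_{n,u_0}(v)\ge c$. Apply Lemma~\ref{lem:contract}
with $\delta=u_0$, put $v_n:=(1-\eps)v$, and conclude with
Lemma~\ref{lem:tolerance}.
\end{proof}

\section{Construction of an infinite cluster}\label{sec:infinite}

Fix $t$ and $\delta>0$ with $\hat t_c<t<t+4\delta<t_c^*$. We first find scales at
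which large grains are numerous and at which paths starting from them rarely end.

\begin{Lem}\label{lem:plateau}
There are $p>0$ and a sequence of pairs $(m,r)$ along which $m\to\infty$ and,
with $s:=s_m$,
\begin{gather}
r_m(t)\le r,\qquad r/s\to0,\qquad s^d\,\Q(r\le\rho\le s)\to\infty,
\label{eq:many}\\
\P[B_{\kappa r}\lr B_{\alpha s}^c\text{ in }\xi_t^{\le r}]\to p
\qquad\text{for every }\alpha>0.\label{eq:plateau}
\end{gather}
\end{Lem}

\begin{proof}
Choose $\hat t_c<t_0<t_1<t$. We claim that $Q_n:=s_n^d\,\Q(\rho\ge r_n(t_1))$ is
unbounded. Otherwise, by (A1), the expected number of grains of $\xi_{t_1}$ with
radius at least $r_k(t_1)$ that meet $B_{2s_k}$ is bounded in $k$. These grains
are independent of the smaller ones. So \eqref{eq:critical} gives
$f_{t_1}(s_k)\le1-c$ for all large $k$.

Put $r:=r_n(t_0)$. In $\xi_{t_1}^{\le r}$ the event $E(s_k)$ depends only on the
grains with $s_k-r\le|x_b|\le2s_k+r$, as one sees by taking a shortest crossing.
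These events are therefore independent for the indices $k$ with $s_k\ge4r$. By
Proposition~\ref{prop:connect} for the pair $(t_0,t_1)$, there is $c'>0$ such
that, with probability at least $c'$, they occur for all $k$ with
$4r\le s_k\le c's_n/4$. By \eqref{eq:rn}, both the number of these indices and
the smallest of them tend to infinity with $n$. This contradiction proves the
claim.

Now put $r:=r_n(t_1)$ and
$g_n(\ell):=\P[B_{\kappa r}\lr B_\ell^c\text{ in }\xi_t^{\le r}]$. Pass to a
subsequence along which $Q_n\to\infty$ and $p_i:=\lim_ng_n(s_{n-i})$ exists for
every $i\ge0$. The numbers $p_i$ increase to a limit $p$, which is positive by
Proposition~\ref{prop:connect} for the pair $(t_1,t)$. Let $i_n\to\infty$ so
slowly that
\[
\max_{i\le2i_n}|g_n(s_{n-i})-p_i|\to0,\qquad L^{-di_n}Q_n\to\infty,\qquad
L^{i_n}r/s_n\to0 .
\]
Take $m:=n-i_n$. Then $r/s\to0$, so $m\to\infty$, and \eqref{eq:plateau} follows
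from the monotonicity of $g_n$. Finally $r_m(t)\le r_m(t_1)\le r$ and
$s^d\Q(\rho>s)\le\beta(s)\to0$, which gives \eqref{eq:many}.
\end{proof}

From now on $(m,r)$ runs through this sequence, $s:=s_m$, and
$\eta_u:=\xi_u^{\le s}$. For a fixed $J\in\N$, to be chosen later, put
$r':=r_{m-J}(t)$. For large $m$ we have $R<r'\le r\le s/4$.

\begin{Lem}\label{lem:local}
There is $c_1>0$, independent of $J$, such that for all large $m$ and all $x,y$
with $|x-y|\le7s$,
\[
\P[B_{\kappa r'}(x)\lr B_{\kappa r'}(y)\text{ in }
\eta_{t+2\delta}|B_{50s}(x)]\ge c_1 .
\]
\end{Lem}

\begin{proof}
Take $c$ and $(v_n)$ from Proposition~\ref{prop:connect} for the pair
$(t,t+\delta)$, and let $k:=\lceil14/c\rceil$. Define $z_0,\dots,z_{2k}$ by
\[
z_{2i}:=x+v_{m-J}+\tfrac ik(y-x),\qquad z_{2i+1}:=z_{2i}+v_m .
\]
By \eqref{eq:many}, for large $m$ the following has probability at least $1/2$:
for every $i$, the process $\eta_{t+2\delta}\setminus\eta_{t+\delta}$ has a grain
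of radius at least $r$ whose center $z_i'$ is within $cs_{m-J}/4$ of $z_i$. This
grain contains $B_{\kappa r}(z_i')$. Condition on
$\eta_{t+2\delta}\setminus\eta_{t+\delta}$.

The vectors $z_0'-x$ and $z_{2k}'-y$ lie in $B_{cs_{m-J}}(v_{m-J})$. The vectors
$z_{2i+1}'-z_{2i}'$ and $z_{2i+1}'-z_{2i+2}'$ lie in $B_{cs}(v_m)$. By
Proposition~\ref{prop:connect}, any two consecutive balls of the list
\[
B_{\kappa r'}(x),\ B_{\kappa r}(z_0'),\ \dots,\ B_{\kappa r}(z_{2k}'),\
B_{\kappa r'}(y)
\]
are connected in $\eta_{t+\delta}|B_{50s}(x)$ with probability at least $c$. The
Harris--FKG inequality gives the result with $c_1:=c^{2k+2}/2$.
\end{proof}

\begin{proof}[Proof of $\hat t_c=t_c=t_c^*$]
We select one grain near each site of a grid and show that, with high
probability, all grains selected in a large box are connected. The parameters are
chosen in this order: a large integer $M$, then large integers $J$ and $N$, and
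finally $m$. Put
\[
\sigma:=s/d,\quad\ell:=\sigma/(10N),\quad
\Gamma_j:=\{z\in\Z^d\mid\|z\|_\infty\le j\},\quad\Gamma:=\Gamma_{2M},\quad
\Lambda:=B_{20Ms}.
\]
By \emph{layer $j$} we mean $\{z\in\Z^d\mid\|z\|_\infty=j\}$. Since $d\ge2$, each
layer is connected by nearest-neighbor steps.

\medskip\noindent\emph{Step 1: selection of grains.}
Let $\zeta$ be an independent copy of $\xi_\delta^{\le s}$ and let $\mathbf e_1$
be the first unit vector. For $z\in\Z^d$ and $0\le i<N$, the \emph{candidate}
$(z,i)$ is the grain of $\zeta$ with lexicographically first center among those
with radius at least $r$ and center in $B_\ell(\sigma z+i\sigma\mathbf e_1/N)$,
if there is one. Denote its center by $x_{z,i}$. The candidate is
\emph{successful} if
\[
B_{\kappa r}(x_{z,i})\lr B_\ell(x_{z,i})^c\text{ in }\xi_t^{\le r}.
\]
Using independent randomness at each site, choose $b_z$ uniformly among the
successful candidates at $z$, if there are any. Let $\cG$ be the event that the
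grains $b_z$, $z\in\Gamma_M$, exist and lie in one cluster of
$(\eta_{t+3\delta}\cup\zeta)|\Lambda$. We will show that $\P[\cG]$ can be made
arbitrarily close to $1$.

By \eqref{eq:many}, all candidates at sites of $\Gamma$ exist with probability
tending to $1$ as $m\to\infty$. In the rest of this step and in Steps 2--4 we
condition on such a $\zeta$. All bounds are uniform in it. Once $r\le\ell$, the
success events depend on grains centered in disjoint regions. They are then
independent, with a common probability $p_m$, and $p_m\to p$. Let $N_z$ be the
number of successes at $z$. Let $\cH$ be the event that
\begin{itemize}
\item[(a)] $\prod_{z\in\Gamma}N_z\ge\frac12(Np_m)^{|\Gamma|}$;
\item[(b)] $B_{\kappa r}(x_{z,i})\lr B_{10Ms}(x_{z,i})^c$ in $\xi_t^{\le r}$ for
every successful candidate with $z\in\Gamma$;
\item[(c)] for no $w\in\Gamma$ does the translate of $E(s)$ by $\sigma w$ occur
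in $\xi_t^{<r'}$.
\end{itemize}
For fixed $M$, we can make $\P[\cH]$ arbitrarily close to $1$ by taking $N$ and
$J$, and then $m$, large. This follows from Chebyshev's inequality for (a), from
\eqref{eq:plateau} for (b), and from \eqref{eq:critical} for (c).

\medskip\noindent\emph{Step 2: a deterministic selection.}
Fix $\bi=(i_z)\in\{0,\dots,N-1\}^\Gamma$ and put $D_z:=B_{\kappa r}(x_{z,i_z})$.
This ball is contained in the candidate $(z,i_z)$. Let $A_\bi$ be the event that
all these candidates are successful. It is increasing and has probability
$p_m^{|\Gamma|}$.

A \emph{class at time $u$} is a component of the intersection graph formed by the
grains of $\eta_u|\Lambda$ and the balls $D_z$, $z\in\Gamma$. We identify a class
with the union of its members. A set \emph{visits} the site $w$ if it contains a
ball $B_{\kappa r'}(x)$ with $|x-\sigma w|\le3s$. The class of $D_w$ always
visits $w$. On $\cH\cap A_\bi$ the following holds as well:
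\begin{equation}\label{eq:visit}
\text{at time $t$, the class of $D_z$ visits a site of layer $j$ whenever }
\|z\|_\infty<j\le2M.
\end{equation}
Indeed, take the path in (b), stopped when it first leaves
$B_{10Ms}(x_{z,i_z})$. Its grains are centered in $\Lambda$ and have diameter at
most $2r\le s/2$. As $x_{z,i_z}$ lies in the cube $\sigma[-j,j]^d$, the path
comes within $s/2$ of the boundary of that cube. So it meets $B_s(\sigma w)$ for
some $w$ in layer $j$, and afterwards it leaves $B_{2s}(\sigma w)$. By (c) it has
a grain of radius at least $r'$ that meets $B_{2s}(\sigma w)$. By (A2) this grain
visits $w$.

\medskip\noindent\emph{Step 3: merging the classes.}
We halve the number of classes repeatedly in nested boxes, following Benjamini
and Tassion \cite{BT17}. Put $k_*:=\lceil\log_2|\Gamma|\rceil$ and, for
$0\le k\le k_*$,
\[
M_k:=2M-k\lfloor M/k_*\rfloor,\qquad u_k:=t+2\delta+k\delta/k_* .
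\]
A class at time $u_k$ is \emph{counted} if it contains some $D_z$ with
$z\in\Gamma_{M_k}$. Let $n_k$ be the number of counted classes. A counted class
is \emph{long} if it visits a site of every layer $j$ with $M_{k+1}<j\le M_k$.
For $k<k_*$, let $F_k$ be the event that there are at least two long classes at
time $u_k$, and that one of them is not joined by time $u_{k+1}$ to any other of
the $n_k$ counted classes. We claim that for large $M$
\begin{equation}\label{eq:round}
\P[F_k\cap A_\bi]\le|\Gamma|\exp(-cM/k_*^3)\,\P[A_\bi],
\end{equation}
where $c>0$ does not depend on $M,J,N,m$ or $\bi$.

Reveal the counted classes at time $u_k$, with the birth times of their grains,
and nothing else. Let $W$ be their union. By the Markov property, the unrevealed
grains of $\eta_{u_{k+1}}|\Lambda$ form a Poisson process $\eta'$. Its law is
obtained from an independent copy of $\eta_{u_{k+1}}|\Lambda$ by deleting the
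grains that meet $W$ and are born by time $u_k$. A grain meeting $W$ is thus kept
with probability at least $c/k_*$.

Suppose that there are at least two long classes. Let $U$ be one of them and put
$V:=W\setminus U$. Let $M_{k+1}<j\le M_k$. Every site $w$ of layer $j$ is visited
by $U$ or by $V$, because the class of $D_w$ is counted. Each of $U$ and $V$
visits some site of the layer. Since the layer is connected, they visit equal or
neighboring sites of it. So there are balls
\[
B_{\kappa r'}(x_j)\subset U,\qquad B_{\kappa r'}(y_j)\subset V,\qquad
|x_j-y_j|\le7s,
\]
with $\big|\|x_j\|_\infty-\sigma j\big|\le3s$.

By Lemma~\ref{lem:local}, with probability at least $c_1$ the independent copy
contains a path from $U$ to $V$ with centers in $B_{50s}(x_j)\subset\Lambda$. In
a shortest such path only the first and the last grain meet $W$. Hence $U\lr V$
in $\eta'|B_{50s}(x_j)$ with conditional probability at least $c/k_*^2$. For
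values of $j$ that are at least $110d$ apart, these balls are disjoint and the
events are independent. There are at least $cM/k_*$ such values. The conditional
probability that $U$ and $V$ are not connected in $\eta'$ is therefore at most
$\exp(-cM/k_*^3)$.

This last event is decreasing in $\eta'$, whereas $A_\bi$ is increasing in
$\eta'$ (taken with its birth times). By the Harris--FKG inequality, their
intersection has conditional probability at most $\exp(-cM/k_*^3)$ times that of
$A_\bi$. Summing over the at most $|\Gamma|$ choices of $U$ and taking
expectations proves \eqref{eq:round}.

Suppose now that $\cH\cap A_\bi$ occurs and $F_k$ does not. By \eqref{eq:visit},
each class at time $u_k$ that contains a $D_z$ with $z\in\Gamma_{M_{k+1}}$ is
long. If there is only one such class, then $n_{k+1}=1$. Otherwise every class
counted at time $u_{k+1}$ contains at least two classes counted at time $u_k$. In
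both cases $n_{k+1}\le\max\{1,n_k/2\}$. Since $n_0\le|\Gamma|$, we get
$n_{k_*}=1$ on $\cH\cap A_\bi$ if no $F_k$ occurs. Let $F_\bi$ be the event that
the balls $D_z$, $z\in\Gamma_M$, are not in one class at time $t+3\delta$. As
$M_{k_*}\ge M$, we have shown that
\begin{equation}\label{eq:fixed}
\P[\cH\cap A_\bi\cap F_\bi]\le\eps(M)\,p_m^{|\Gamma|},\qquad
\eps(M):=k_*|\Gamma|\exp(-cM/k_*^3).
\end{equation}
Note that $\eps(M)\to0$ as $M\to\infty$.

\medskip\noindent\emph{Step 4: the random selection.}
Given all grains, $\bi$ is selected with probability
$\ind_{A_\bi}/\prod_{z\in\Gamma}N_z$. By (a) and \eqref{eq:fixed},
\[
\P[\cH\setminus\cG]\le\sum_\bi\frac{2}{(Np_m)^{|\Gamma|}}\,
\P[\cH\cap A_\bi\cap F_\bi]\le2\eps(M).
\]
With Step 1, and after averaging over $\zeta$, this shows that $\P[\cG]$ can be
made arbitrarily close to $1$.

\medskip\noindent\emph{Step 5: percolation.}
Call $z\in\Z^d$ open if the translate of $\cG$ by $M\sigma z$ occurs. The states
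of two sets of sites at $\ell^\infty$-distance greater than $40d$ are
independent. A site process on $\Z^d$ with a fixed range of dependence percolates
if its marginals are close enough to $1$ \cite{LSS97}. For neighboring $z,z'$ the
boxes $Mz+\Gamma_M$ and $Mz'+\Gamma_M$ overlap, so if both sites are open they
share a selected grain. Thus, for suitable parameters,
$\eta_{t+3\delta}\cup\zeta$ has an infinite cluster. This process has the law of
$\xi_{t+4\delta}^{\le s}$. Hence $t_c^*\le t_c(s)\le t+4\delta$, contrary to the
choice of $t$ and $\delta$.

The assumption $\hat t_c<t_c^*$ is therefore false. As
$\hat t_c\le t_c\le t_c^*$, the three values agree.
\end{proof}

\section{The size of the zero cluster}\label{sec:size}

The remaining assertions follow from $\hat t_c=t_c$ by known arguments; compare
\cite{Gou08,GT19}. We include them because our grains need not be balls.

\begin{proof}[Proof of Theorem~\ref{thm:main}, items 1 and 2]
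Let $t>0$ and $s\ge R$. By (A2), the origin is covered by a grain of $\xi_t$ with
radius greater than $2s$ with probability at least
$1-e^{-c\beta(2s)}\ge c'\beta(2s)$. This grain belongs to $C_0$. It forces
$\rho(C_0)>s$ and has volume at least $cs^d$. The Mecke equation and (A1) give
\[
t\,\E\,\lambda^d\Big(\bigcup_{b\in C_0}b\Big)\le\E|C_0|\le
C\,\E(1+\rho(C_0))^d .
\]
Since $p\int_0^\infty s^{p-1}\beta(s)\,ds=\int\rho^{d+p}\,d\Q$, the implications
from left to right in \eqref{eq:radius} and \eqref{eq:number} hold for every
$t>0$.

Now let $t<t_c=\hat t_c$, so that $f_t(s)\to0$, and assume
$\int\rho^{d+p}\,d\Q<\infty$. By \eqref{eq:renorm},
$f_t(Ls)\le\frac12L^{-p}f_t(s)+C\beta(s)$ for large $s$. Hence
$I(S):=\int_1^Ss^{p-1}f_t(s)\,ds$ satisfies $I(S)\le I(LS)\le C+I(S)/2$, and so
it is bounded. Since $\P[\rho(C_0)>2s]\le\Q(\rho>s)+f_t(s)$, we obtain
$\E\rho(C_0)^p<\infty$. The case $p=d$ gives $\E|C_0|<\infty$. This proves
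item~1.

Let $t=t_c$. By Lemma~\ref{lem:dichotomy}, $\liminf_sf_t(s)\ge2\eps_0$. Suppose
that $\E|C_0|<\infty$. We have just seen that then $\int\rho^{2d}\,d\Q<\infty$,
so $s^d\beta(s)\to0$. All connections below are in $\xi_t$. As $Z_0\supset B_1$
with positive probability, the Mecke equation gives
$\int\P[B_1\lr B_1(y)]\,dy<\infty$. A grain $b$ is covered by $C(1+\rho(b))^d$
unit balls centered in $b$. Therefore
\[
\varphi(S):=\int\ind\{b\not\subset B_S\}\,\P[B_1\lr b]\,(1+\rho(b))^d\,\nu(db)
\]
is finite and tends to $0$ as $S\to\infty$.

Put $\theta(s):=\P[B_1\lr B_s^c]$ and let $s\ge4S\ge4$. On a path from $B_1$ to
$B_s^c$ consider the first grain $b$ not contained in $B_S$. It meets $B_S$, so
either $\rho(b)>s/8$ or $b\subset B_{s/2}$. In the second case
$\P[b\lr B_s^c]\le C(1+\rho(b))^d\,\theta(s/2)$. The Mecke equation, the BK
inequality and \eqref{eq:large} give
\[
\theta(s)\le C\varphi(S)\,\theta(s/2)+C\beta(s/8).
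\]
Choose $S$ with $C\varphi(S)\le2^{-d-1}$. Then
$s^d\theta(s)\le\frac12(s/2)^d\theta(s/2)+o(1)$, so $s^d\theta(s)\to0$. Covering
$B_s$ by unit balls gives $f_t(s)\le Cs^d\theta(s)\to0$, a contradiction. This
proves item~2.
\end{proof}

\end{document}
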